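\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\setlength{\parskip}{.2cm}
\title{The Wave Trace of the Basic Laplacian on the Singular Strata of a Riemannian Foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the wave trace of the basic Laplacian of a Riemannian foliation whose leaf closures may vary in dimension, for an arbitrary bundle-like metric. We prove that the trace has a complete classical expansion at every clean period, including the periods of geodesics that cross or lie in the singular strata, and at $t=0$ with no hypothesis. For a generic metric every non-zero period is clean, so the trace formula holds on the whole line. We also obtain Weyl's law with the optimal remainder, and prove Richardson's conjecture that the basic heat trace has no logarithmic terms. An example shows that cleanness within each stratum is not sufficient. The results hold as well for the invariant spectrum of any compact group of isometries.
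\end{abstract}

\section{Introduction}

Let $\mathcal F$ be a Riemannian foliation of codimension $q$ on a closed connected manifold $M$ with a bundle-like metric $g_M$. A function is basic if it is constant on the leaves. The basic Laplacian $\Delta_B$ is the self-adjoint operator defined by the form $\int_M|du|^2$ on basic functions. It has discrete spectrum $\lambda_1^B\le\lambda_2^B\le\cdots$, and its wave trace is the tempered distribution
\[
\Tr U_B(t)=\sum_j e^{-it\sqrt{\lambda_j^B}}.
\]
The leaf closures of maximal dimension fill an open dense set, the regular stratum. The others form the singular strata. We write $d$ for the codimension of the regular leaf closures and assume $d\ge1$, that is, that no leaf is dense.

Sandoval \cite{S1} related the singularities of $\Tr U_B$ to the lengths of relatively closed geodesics orthogonal to the leaf closures. The main trace formula of that paper, Theorem 3.2, is an expansion of Duistermaat--Guillemin type \cite{DG} at clean non-zero periods. It assumes that the mean curvature is basic, that the geodesics stay in the regular stratum, and that their lengths are separated from those of all other relatively closed geodesics. The paper leaves open whether there is such an expansion at every period.

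Our goal is to answer this question. The answer is yes at $t=0$ for every bundle-like metric, and yes at all periods for a generic one. It is no in general, even at a period carried by a single geodesic that fills a singular stratum. The condition that gives an expansion is the cleanness condition of \cite{DG}, with the tangent space of the phase space replaced by its tangent cone.

The problem is equivalent to one about a compact group $G$ of isometries, and most earlier work is in that setting. Guillemin and Uribe \cite{GU} and Cassanas \cite{Ca} proved trace formulas when the symplectic reduction is regular. Weich \cite{We} allowed arbitrary linear actions on $\R^n$, at non-zero periods, under a nondegeneracy hypothesis that makes the usual stationary phase theorem applicable. That theorem can fail to apply on an open set of metrics, namely at an elliptic geodesic in a singular stratum (Section \ref{s:elliptic}). Our theorem covers this case. Corollary 3.4 of \cite{S1} and the preprint \cite{S2} state expansions at singular periods under a condition imposed within each stratum. Section \ref{s:degenerate} shows that a condition transverse to the strata is needed as well.

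At $t=0$, Donnelly \cite{Do} and Br\"uning and Heintze \cite{BH1} found the leading term of Weyl's law. For general actions Ramacher \cite{Ra} obtained the remainder $O(\lambda^{d-1}(\log\lambda)^\Lambda)$, where $\Lambda$ depends on the orbit types. Br\"uning and Heintze \cite{BH2} expanded the heat trace in powers of $\tau^{1/2}$ and $\log\tau$, and showed that no logarithms occur for connected groups of rank one. Br\"uning and Schr\"oder \cite{BS} excluded them in constant curvature and for certain warped products. Complete expansions of the related oscillatory integrals are known for circle actions \cite{KR}. Richardson \cite[Conjectures 2.5, 2.6]{Ri} conjectured that logarithms never occur in the heat trace, for groups or for foliations. We prove this, and we remove the logarithm from the remainder in Weyl's law for the invariant spectrum.

We do not resolve singularities. At a non-zero period we rescale normally to the critical set and integrate by parts along the isotropy group. At $t=0$ we pass to a maximal torus, as the rank one result of \cite{BH2} suggests, and reduce the problem to linear projections of an orthant, familiar from Duistermaat--Heckman theory. The genericity theorem is a version of the bumpy metric theorem \cite{An}. Its division into a first order and a second order perturbation follows White \cite{Wh}.

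Section 2 describes the setting and defines cleanness. Section 3 states the results, Section 4 proves them, and Section 5 gives examples defined by suspensions.

\section{The Setting and Basic Results}

\subsection{The Basic Manifold}\label{s:basic}

Let $\pi:\widehat M\to M$ be the transverse orthonormal frame bundle, with group $G=O(q)$. By Molino's theorem \cite{Mo}, the closures of the leaves of the lifted foliation are the fibres of an equivariant fibration $\rho:\widehat M\to W$ onto a closed $G$-manifold. Fix invariant metrics on $\widehat M$ and $W$ for which $\pi$ and $\rho$ are Riemannian submersions \cite[Section 2]{Ri}. Let $\phi\,d\mathrm{vol}_W$ be the push-forward by $\rho$ of the invariant measure on $\widehat M$ that lifts $d\mathrm{vol}_M$.

The relation $\pi^*u=\rho^*\tilde u$ identifies basic functions with $G$-invariant functions on $W$, and
\[
\int_M|u|^2=\int_W|\tilde u|^2\phi,\qquad \int_M|du|^2=\int_W|d\tilde u|^2\phi .
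\]
Conjugating by $\phi^{1/2}$, we see that $\Delta_B$ is unitarily equivalent to the restriction to invariant functions of a non-negative operator $L=\Delta_W+V$, with $V$ smooth and invariant. This reduction is taken from \cite{Ri}. It needs no assumption on the mean curvature.

From now on $W$ may be any closed Riemannian manifold with an isometric action of a compact Lie group $G$ and a smooth positive invariant weight $\phi$, such that $W/G$ is connected and has dimension $d\ge1$. We put $n=\dim W$ and keep the notation $\Delta_B$ for the restriction of $L$ to invariant functions. By \cite{Do,BH1} (see also \cite[Theorem 2.3]{Ri}),
\begin{equation}\label{e:leading}
\Tr e^{-\tau\Delta_B}\sim(4\pi\tau)^{-d/2}\Vol(W/G),\qquad\tau\downarrow0 .
\end{equation}

\subsection{The Symplectic Setting}

Let $\alpha$ and $\omega$ be the canonical forms of $T^*W$. Let $p(x,\xi)=|\xi|$, with hamiltonian field $\Xi$ and flow $\Phi^t$. For $X\in\g$ write $X_z$ for the induced vector at $z\in T^*W$. The moment map is $\mu_X(z)=\alpha(X_z)$, and the phase space of our problem is
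\[
Z=\{z\in T^*W: p(z)=1,\ \mu(z)=0\}.
\]

For a foliation, the pull-back of $z\in Z$ along a fibre of $\rho$ descends to a set of unit covectors on $M$. They are conormal to a leaf closure, and they form the closure of one holonomy orbit. Thus $Z/G$, with its flow, describes the geodesics of $M$ orthogonal to the leaf closures, modulo the closure of holonomy.

For $z\in Z$ the space $E_z=\g z\oplus\R\Xi$ is isotropic, and its symplectic orthogonal is $E_z^\omega=\ker d\mu\cap\ker dp$. The stabilizer $G_z$ acts on the symplectic space $N_z=E_z^\omega/E_z$. For $Y\in\g_z$ the function $\mu_Y$ is critical at $z$, and $\Hess\mu_Y(v,v)=\pm\omega(Yv,v)$. We set
\[
\Gamma_z=\{v\in E_z^\omega:\ \omega(Yv,v)=0\text{ for all }Y\in\g_z\}.
\]
This is the tangent cone of $Z$ at $z$ (compare \cite{AMM}), although we use only the formula. It satisfies $\Gamma_z+E_z=\Gamma_z$.

\subsection{Relatively Closed Geodesics and Cleanness}

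\begin{defn}
A number $T\in\R$ is a \emph{period} if the compact set
\[
C_T=\{(g,z)\in G\times Z:\ g\Phi^Tz=z\}
\]
is non-empty. If $T\ne0$, the geodesic through such a point $z$ is \emph{relatively closed}. We identify geodesics that differ by the action of $G$ and a shift of time. The set of periods is denoted by $\mathcal T$.
\end{defn}

The linearization of the fixed point equation at $(g,z)\in C_T$ is
\begin{equation}\label{e:lin}
X_z+d(g\Phi^T)v=v,
\end{equation}
where $X\in\g$ stands for the tangent vector to $\sigma\mapsto e^{\sigma X}g$.

\begin{defn}\label{d:clean}
A period $T$ is \emph{clean} if each component of $C_T$ is a submanifold and, at each of its points, every solution $(X,v)\in\g\times\Gamma_z$ of \eqref{e:lin} is tangent to it.
\end{defn}

Over the regular stratum $Z$ is a manifold with tangent space $\Gamma_z=E_z^\omega$. There Definition \ref{d:clean} is the usual clean intersection condition.

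The map $d(g\Phi^T)$ preserves $E_z$, so it induces a symplectic map $P_{g,z}$ of $N_z$, the linear Poincar\'e map.

\begin{defn}
A relatively closed geodesic through $z$ is \emph{nondegenerate} for the period $T$ if, for every $g$ with $(g,z)\in C_T$, the map $P_{g,z}$ fixes no non-zero vector of the cone $\Gamma_z/E_z$.
\end{defn}

The maps $P_{g,z}$ are allowed to have the eigenvalue $1$.

\subsection{The Trace as an Oscillatory Integral}

For $\chi\in C_c^\infty(\R)$ put $\check\chi(\lambda)=(2\pi)^{-1}\int\chi(t)e^{i\lambda t}dt$ and
\[
I_\chi(\lambda)=\frac1{2\pi}\int\chi(t)e^{i\lambda t}\Tr U_B(t)\,dt=\sum_j\check\chi\Bigl(\lambda-\sqrt{\lambda_j^B}\Bigr).
\]
This decreases rapidly as $\lambda\to-\infty$. All expansions below are for $\lambda\to+\infty$.

\begin{prop}\label{p:osc}
Modulo $O(\lambda^{-\infty})$, $I_\chi$ is a finite sum of integrals
\begin{equation}\label{e:osc}
\lambda^n\int e^{i\lambda\psi}\,b\;d\eta\,dx\,dt\,dg,\qquad\psi=t+S(g,t,x,\eta)-x\cdot\eta .
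\end{equation}
Here $S$ generates $g\Phi^t$ in local coordinates. The amplitude $b\sim\sum b_j\lambda^{-j}$ is supported in an arbitrarily small neighbourhood of a point $(g_0,t_0,z_0)$ with $t_0\in\operatorname{supp}\chi$ and $(g_0,z_0)\in C_{t_0}$.

With $\zeta=(x,\partial_xS)$, the variables $(g,t,\zeta)$ are local coordinates, and
\begin{equation}\label{e:grad}
\partial_t\psi=1-p(\zeta),\quad Y^R\psi=-\mu_Y(\zeta),\quad(-\partial_\eta\psi,\partial_x\psi)=\zeta-(g\Phi^t)^{-1}\zeta ,
\end{equation}
where $Y^R$ is the derivative along $\sigma\mapsto e^{\sigma Y}g$. The critical set of $\psi$ is $\{(g,t,z):(g,z)\in C_t\}$, and $\psi=t$ on it.
\end{prop}

\begin{proof}
Let $R_gu(x)=u(g^{-1}x)$. Then $\Tr U_B(t)=\int_G\Tr(R_ge^{-it\sqrt L})\,dg$, and $R_ge^{-it\sqrt L}$ is a family of classical Fourier integral operators of order zero associated with $g\Phi^t$ \cite{DG}. Use a microlocal partition of unity. The pieces on which $g\Phi^t$ has no fixed point have smooth trace.

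Near a fixed point we can choose coordinates in which the kernel is $\int e^{i(S-y\cdot\eta)}a\,d\eta$, with $a$ classical of order zero \cite[Proposition 25.3.3]{Ho}. Here $S$ is homogeneous of degree one in $\eta$, $\det\partial_x\partial_\eta S\ne0$, and $g\Phi^t(\partial_\eta S,\eta)=(x,\partial_xS)$. This gives the third identity in \eqref{e:grad}. The first two are the Hamilton--Jacobi equations. The second holds because $S(e^{\sigma Y}g,t,x,\eta)=S(g,t,e^{-\sigma Y}x,\eta)$.

Set $y=x$ and replace $\eta$ by $\lambda\eta$. Integration by parts in $t$ confines $\eta$ to a compact set away from $0$, and the pieces without critical points are then negligible. At a critical point $S=\eta\cdot\partial_\eta S=x\cdot\eta$.
\end{proof}

In particular $\operatorname{sing\,supp}\Tr U_B\subset\mathcal T$, which is the known Poisson relation \cite{Do,S1,S2}.

\section{Main Results}

No assumption is made below on the mean curvature or on the strata that a geodesic meets.

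\begin{thm}\label{t:clean}
Let $T\ne0$ be a clean period. Then $T$ is isolated in $\mathcal T$, and $C_T$ has finitely many components $C$. Put $e_C=\dim C-\dim G$. If $\chi$ is supported close to $T$ and equals $1$ near $T$, then
\begin{equation}\label{e:main}
I_\chi(\lambda)\sim e^{i\lambda T}\sum_C\sum_{j=0}^\infty a_{C,j}\,\lambda^{\frac{e_C-1}2-j}.
\end{equation}
If all relatively closed geodesics of period $T$ are nondegenerate, then they are finite in number, $T$ is clean, and every $e_C$ equals $1$.
\end{thm}

Equivalently, near $T$ the wave trace is a finite sum of classical conormal distributions with leading terms proportional to $(t-T-i0)^{-(e_C+1)/2}$. The coefficient $a_{C,0}$ is given in Remark \ref{r:coeff}. It is a regularized integral over $C$ of the usual stationary phase density, which need not be integrable.

The set $C_0$ is in general not a manifold. Nevertheless no hypothesis is needed at $t=0$. Let $\omega_d$ be the volume of the unit ball of $\R^d$.

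\begin{thm}\label{t:zero}
The point $0$ is isolated in $\mathcal T$. If $\chi$ is supported close to $0$ and equals $1$ near $0$, then
\begin{equation}\label{e:zero}
I_\chi(\lambda)\sim\sum_{j=0}^\infty c_j\lambda^{d-1-j},\qquad c_0=\frac{d\,\omega_d\Vol(W/G)}{(2\pi)^d}.
\end{equation}
Moreover, the heat trace has an expansion without logarithms:
\begin{equation}\label{e:heat}
\Tr e^{-\tau\Delta_B}\sim(4\pi\tau)^{-d/2}\sum_{j=0}^\infty h_j\tau^{j/2},\qquad\tau\downarrow0 .
\end{equation}
\end{thm}

\begin{cor}\label{c:weyl}
The counting function $N_B(\lambda)=\#\{j:\lambda_j^B\le\lambda^2\}$ satisfies
\[
N_B(\lambda)=\frac{\omega_d\Vol(W/G)}{(2\pi)^d}\,\lambda^d+O(\lambda^{d-1}).
\]
\end{cor}

The remainder is optimal for every $d$ (Section \ref{s:spheres}). Finally, the hypothesis of Theorem \ref{t:clean} is generically satisfied at all periods at once.

\begin{thm}\label{t:generic}
Let $g_M$ be any bundle-like metric. For $f$ in a residual subset of the real smooth basic functions, every relatively closed geodesic of $e^{2f}g_M$ is nondegenerate for all of its non-zero periods. For these metrics $\mathcal T$ is discrete, and
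\[
\Tr U_B=\sum_{T\in\mathcal T}\nu_T\mod C^\infty(\R).
\]
Here the sum is locally finite, $\nu_T$ is singular at most at $T$, $\nu_0$ has the expansion \eqref{e:zero}, and every other $\nu_T$ has the expansion \eqref{e:main} with $e_C=1$.
\end{thm}

In this theorem the metrics on $\widehat M$ and $W$ are also multiplied by $e^{2f}$, which preserves the setting of Section \ref{s:basic}. The same statement holds for invariant conformal factors on any $G$-manifold.

Some hypothesis at $T\neq0$ is necessary, by Section \ref{s:degenerate}. We do not treat the non-generic non-zero periods for which $C_T$ is not a manifold, and we do not claim that $a_{C,0}$ is always non-zero.

\section{Proof of the Main Results}

\subsection{Clean Periods}

We first extend the stationary phase theorem to critical manifolds whose normal Hessian may degenerate.

\begin{lem}\label{l:phase}
Let $\psi(c,y)$ be smooth and real near the origin of $\R^k\times\R^m$, with $\psi$ and $d\psi$ vanishing on $\{y=0\}$. Put $A(c)=\partial_y^2\psi(c,0)$ and $\psi_2(c,y)=\frac12\langle A(c)y,y\rangle$. Suppose that
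\begin{equation}\label{e:hyp}
y\ne0\ \text{ and }\ A(0)y=0\quad\Longrightarrow\quad\partial_c\psi_2(0,y)\ne0 .
\end{equation}
Then, in some neighbourhood of the origin, all critical points of $\psi$ have $y=0$. For smooth $b$ supported in this neighbourhood,
\[
\int e^{i\lambda\psi}b\,dc\,dy\sim\lambda^{-m/2}\sum_{j=0}^\infty\beta_j\lambda^{-j},
\]
where
\begin{equation}\label{e:beta}
\beta_0=\lim_{\varepsilon\downarrow0}\int\det\Bigl(\frac{\varepsilon-iA(c)}{2\pi}\Bigr)^{-1/2}b(c,0)\,dc .
\end{equation}
\end{lem}

\begin{proof}
Write $\psi=\langle B(c,y)y,y\rangle$ with $B$ smooth, and put $\psi_h(c,y)=\langle B(c,hy)y,y\rangle$. With $h=\lambda^{-1/2}$ the integral equals $h^mK(h)$, where
\[
K(h)=\int e^{i\psi_h(c,y)}b(c,hy)\,dc\,dy .
\]
This is defined for $h\ne0$, and the substitution $y\mapsto-y$ shows that it is even. It suffices to prove that $K$ extends smoothly to $h=0$.

Only the region $|y|\ge1$, $|c|\le\delta$, $|hy|\le\delta$ needs attention. There $|h|\le\delta/|y|$. Hence $\partial_h^j\psi_h$ and $\partial_h^j[b(c,hy)]$ are symbols in $y$ of orders $j+2$ and $j$, uniformly in $h$ and $c$.

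By \eqref{e:hyp} and homogeneity, $|\partial_c\psi_2(0,y)|+|y||\partial_y\psi_2(0,y)|$ is bounded below by a positive multiple of $|y|^2$. Replacing $\psi_2(0,y)$ by $\psi_h(c,y)$ changes this expression by $O(\delta|y|^2)$. So for small $\delta$,
\[
R:=|\partial_c\psi_h|^2+|y|^2|\partial_y\psi_h|^2\ge\mathrm{const}\cdot|y|^4 .
\]
Taking $|y|=1$ proves the statement about critical points. The operator
\[
(iR)^{-1}\bigl(\partial_c\psi_h\cdot\partial_c+|y|^2\,\partial_y\psi_h\cdot\partial_y\bigr)
\]
fixes $e^{i\psi_h}$, and its transpose lowers the order of a symbol by two.

Now differentiate $K$ any number of times and integrate by parts sufficiently often with this operator. The resulting integrand is continuous in $h$ through $0$, and it has an integrable bound independent of $h$. Thus $K$ is smooth, and $K(0)$ is the oscillatory integral $\int e^{i\psi_2}b(c,0)\,dc\,dy$. The factor $e^{-\varepsilon|y|^2/2}$ is a symbol of order zero, uniformly in $\varepsilon$. Inserting it and integrating in $y$ gives \eqref{e:beta}.
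\end{proof}

\begin{proof}[Proof of Theorem \ref{t:clean}]
Let $C\subset C_T$ be a submanifold such that every solution of \eqref{e:lin} in $\g\times\Gamma_z$, at each point of $C$, is tangent to $C$. Regard $C$ as part of the critical set of $\psi$, and fix a point $(g,T,z)$ of it.

By \eqref{e:grad}, the kernel of the Hessian of $\psi$ at this point consists, in the coordinates $(g,t,\zeta)$, of the vectors $(X,s,v)$ with
\[
v\in E_z^\omega,\qquad X_z+s\,\Xi+d(g\Phi^T)v=v .
\]
Apply $\alpha$ to the second equation. Since $g\Phi^T$ preserves $\alpha$, while $\alpha(X_z)=0$ and $\alpha(\Xi)=1$, we get $s=0$. So $(X,v)$ solves \eqref{e:lin}.

Choose coordinates $(c,y)$ centred at the point, with $C=\{y=0\}$. We verify \eqref{e:hyp} for $\psi-T$. Suppose that $y\ne0$ and $A(0)y=0$. The vector $(0,y)$ lies in the kernel of the Hessian and is not tangent to $C$. Hence $v=d\zeta(0,y)$ does not lie in $\Gamma_z$, and there is $Y\in\g_z$ with $\Hess\mu_Y(v,v)\ne0$.

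The pair $(Y,0)$ solves \eqref{e:lin}, so $Y^R$ is tangent to $C$ at the origin. Thus $Y^R=\theta\cdot\partial_c+\theta'\cdot\partial_y$ with $\theta'(0,0)=0$. Evaluate the identity $Y^R\psi=-\mu_Y(\zeta)$ at $(0,\sigma y)$ as $\sigma\to0$. There $\theta'=O(\sigma)$, and $\partial_y\psi=O(\sigma^2)$ because $A(0)y=0$. Since $\mu_Y$ vanishes to second order at $z$, the coefficients of $\sigma^2$ give
\[
\theta(0,0)\cdot\partial_c\psi_2(0,y)=-\tfrac12\Hess\mu_Y(v,v)\ne0 .
\]
This proves \eqref{e:hyp}.

By Lemma \ref{l:phase}, $C$ is open in the critical set $\bigcup_t C_t\times\{t\}$. If $T$ is clean, compactness now shows that $T$ is isolated and that $C_T$ has finitely many components. Apply the lemma to each term $b_j$ in \eqref{e:osc}. The codimension of $C$ is $m=\dim G+1+2n-\dim C$, so $n-m/2=(e_C-1)/2$. This proves \eqref{e:main}.

Finally, let a geodesic through $z$ be nondegenerate. The orbit $G\Phi^{\R}z$ is a compact manifold with tangent space $E_z$. The part $C$ of $C_T$ lying over it is a bundle whose fibres are cosets of the stabilizers. So $C$ is a compact manifold of dimension $\dim E_z+\dim G_z=\dim G+1$.

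By nondegeneracy, a solution of \eqref{e:lin} in $\g\times\Gamma_z$ has $v\in E_z$, and $v$ determines $X$ modulo $\g_z$. These solutions therefore lie in a linear space of solutions of dimension at most $\dim C$. That space contains the tangent space of $C$, so the two coincide. By the first part of the proof $C$ is open in $C_T$, and the last assertion follows by compactness.
\end{proof}

\begin{rem}\label{r:coeff}
The coefficient $a_{C,0}$ is the sum of the limits \eqref{e:beta} over the pieces \eqref{e:osc} that meet $C$, with $b$ equal to $b_0$ times the Jacobian of the coordinates $(c,y)$. Where $A(c)$ is invertible, the integrand tends to the usual stationary phase density, including its Maslov factor.
\end{rem}

\subsection{The Singularity at Zero}

The following model integral accounts for the absence of logarithms.

\begin{lem}\label{l:model}
Let $w_1,\dots,w_k$ be linear forms on $\R^l$. For $Y\in\R^l$, and $u=(u',u_1,\dots,u_k)$ and $\eta=(\eta',\eta_1,\dots,\eta_k)$ in $\R^{m}\times\C^k$, put
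\begin{equation}\label{e:B}
B(u,Y,\eta)=u'\cdot\eta'+\sum_jw_j(Y)\operatorname{Re}(iu_j\overline{\eta_j}).
\end{equation}
For every Schwartz function $b$, the integral $\int e^{i\lambda B}b\,du\,dY\,d\eta$ has a complete asymptotic expansion in integer powers of $\lambda^{-1}$.
\end{lem}

\begin{proof}
Stationary phase in $(u',\eta')$ gives integer powers with Schwartz coefficients, so we may assume $m=0$. We have $\operatorname{Re}(iu_j\overline{\eta_j})=|z_j^+|^2-|z_j^-|^2$, where $z_j^\pm=(iu_j\pm\eta_j)/2$. After renaming, the phase is $\sum_{j=1}^{2k}w_j(Y)|z_j|^2$.

Average $b$ over the rotations of each $z_j$. The result is a function $\tilde b(Y,s)$ of $Y$ and $s_j=|z_j|^2$. It is smooth up to the boundary of the orthant $\R_+^{2k}$, and it decreases rapidly with all its derivatives, because $r^{-1}\partial_r$ preserves even Schwartz functions of $r$. Put $w(s)=\sum s_jw_j$ and $F(\xi,s)=\int e^{iY\cdot\xi}\,\tilde b(Y,s)\,dY$. The integral is a constant multiple of
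\[
\int_{\R_+^{2k}}F(\lambda w(s),s)\,ds .
\]

Cut the orthant along the zero sets of those components of $w$ that do not vanish identically. Subdivide the resulting polyhedral cones into simplicial cones. Each of these is mapped by $w$ into a single closed orthant of $\R^l$.

On one such cone write $s=s'+s''$. Here $s''$ is a non-negative combination of the generators killed by $w$, and $s'$ is a non-negative combination of the other $k'$ generators. The images of the latter are non-zero and lie in one orthant, so $|w(s')|\ge\mathrm{const}\cdot|s'|$. Rescaling $s'$, we find that the cone contributes a constant multiple of
\[
\lambda^{-k'}\int F\bigl(w(s'),\lambda^{-1}s'+s''\bigr)\,ds'\,ds'' .
\]
The integrand and all its derivatives with respect to $\lambda^{-1}\in[0,1]$ decrease rapidly in $(s',s'')$, uniformly in $\lambda^{-1}$. Taylor's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:zero}]
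\emph{Reduction to a torus.} Embed $G$ in a unitary group $G'$ with a bi-invariant metric. Give $W'=(G'\times W)/G$ the quotient metric, and the weight obtained by pushing forward the product of Haar measure and $\phi\,d\mathrm{vol}_W$. Replacing $(W,G)$ by $(W',G')$ changes neither the invariant spectrum, nor the orbit space, nor the periods. So we may assume that $G$ is connected.

For a Schwartz function $F$, the trace $\Tr(R_g^{-1}F(\sqrt L))$ is a class function of $g$. By Weyl's integration formula,
\begin{equation}\label{e:weylint}
\Tr F(\sqrt{\Delta_B})=\int_{\mathbb T}D(g)\Tr\bigl(R_g^{-1}F(\sqrt L)\bigr)\,dg ,
\end{equation}
where $\mathbb T$ is a maximal torus and $D$ is smooth. The right side is an integral over $\mathbb T\times W$ of the kernel of $F(\sqrt L)$ at $(gx,x)$. Take a partition of unity on $\mathbb T\times W$. For the heat kernel, and for the wave kernel at small times, only neighbourhoods of points with $g_0x_0=x_0$ contribute.

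\emph{A normal form.} Let $K$ be the stabilizer of $x_0$ in $\mathbb T$, let $\mathfrak m$ be a complement to its Lie algebra $\mathfrak k$, and let $\mathcal V$ be the normal space to $\mathbb Tx_0$ at $x_0$. Use the coordinates $x=e^{x'}\exp_{x_0}(x'')$, with $(x',x'')\in\mathfrak m\times\mathcal V$, and $g=g_0e^Xe^Y$, with $(X,Y)\in\mathfrak m\times\mathfrak k$. Since $\mathbb T$ is abelian,
\[
gx-x=\bigl(X,(g_0e^Y-1)x''\bigr).
\]
Split $\mathcal V=\mathcal V_0\oplus\mathcal V_1\oplus\C^k$ under $K$ as follows. The map $g_0-1$ is invertible on $\mathcal V_1$ and zero on the other summands. The element $e^Y$ acts trivially on $\mathcal V_0$, and by $e^{iw_j(Y)}$ on the $j$th copy of $\C$. For small $Y$ make the invertible substitution
\[
u'=\bigl(X,(g_0e^Y-1)x''_{\mathcal V_1}\bigr),\qquad u_j=\frac{e^{iw_j(Y)}-1}{iw_j(Y)}\,x''_j .
\]
Then $(gx-x)\cdot\eta=B(u,Y,\eta)$, as in \eqref{e:B}. The variables that do not occur in $B$ can be integrated out.

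\emph{The heat trace.} In these coordinates the standard parametrix \cite{Gi} expands the kernel of $e^{-L/\lambda^2}$, with uniform remainders, as
\[
\sum_{j\ge0}\lambda^{n-j}\int e^{i\lambda(x-y)\cdot\eta}a_j(x,\eta)\,d\eta ,
\]
where each $a_j$ is a polynomial in $\eta$ times a Gaussian. By Lemma \ref{l:model}, the heat trace has an expansion in integer powers of $\lambda^{-1}=\tau^{1/2}$. Its first term is given by \eqref{e:leading}, and \eqref{e:heat} follows.

\emph{The wave trace.} For small $t$ the generating function of $\Phi^t$ is $x\cdot\eta-t\tilde p(t,x,\eta)$, where $\tilde p$ is positive and homogeneous of degree one in $\eta$. As in Proposition \ref{p:osc}, formula \eqref{e:weylint} expresses $I_\chi$ through integrals $\lambda^n\int e^{i\lambda\psi}b$ with classical amplitudes and with
\[
\psi=B(u,Y,\eta)+t\bigl(1-\tilde p(t,gx,\eta)\bigr).
\]
We may assume that $1/4\le\tilde p\le4$ on the support. Substitute
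\[
\eta=\frac{r\,\vartheta}{\tilde p(t,gx,\vartheta)}\quad(|\vartheta|=1),\qquad\tilde u=\frac{r\,u}{\tilde p(t,gx,\vartheta)}.
\]
At $u=0$ the differential of $u\mapsto\tilde u$ is a positive multiple of the identity. So this is a change of variables for small $u$, uniformly in the other variables, and we choose the partition of unity accordingly. Since $B$ is bilinear in $(u,\eta)$,
\[
\psi=B(\tilde u,Y,\vartheta)+t(1-r).
\]
All critical points of this phase have $t=0$. A point of $C_t$ with small $t$ is conjugate to one with $g\in\mathbb T$, and so gives such a critical point. Hence $0$ is isolated in $\mathcal T$.

Stationary phase in $(t,r)$ gives an expansion in integer powers of $\lambda^{-1}$. Its coefficients are integrals of $e^{i\lambda B(\tilde u,Y,\vartheta)}$ against smooth compactly supported amplitudes. In each of them insert a factor $\int\beta(r)\,dr=1$, with $\beta\in C_c^\infty((1,2))$, and substitute $\tilde u=ru$ and $\eta=r\vartheta$. The phase becomes $B(u,Y,\eta)$ again, now with $\eta\in\R^n$ and a smooth compactly supported amplitude. By Lemma \ref{l:model}, $I_\chi$ has a complete expansion in integer powers of $\lambda$.

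\emph{The leading term.} Since $\Tr U_B$ is tempered and $\chi=1$ near $0$,
\[
\Tr e^{-\tau\Delta_B}-\int e^{-\tau\lambda^2}I_\chi(\lambda)\,d\lambda=\Bigl\langle\Tr U_B,\ \frac{(1-\chi)e^{-t^2/4\tau}}{\sqrt{4\pi\tau}}\Bigr\rangle=O(\tau^\infty).
\]
A term $\lambda^k$ of $I_\chi$ with $k\ge0$ contributes $\frac12\Gamma(\frac{k+1}2)\tau^{-(k+1)/2}+O(1)$ to the integral. A term $\lambda^{-1}$ contributes $-\frac12\log\tau+O(1)$, and the rest contributes $O(1)$. Comparison with \eqref{e:leading} and \eqref{e:heat} proves \eqref{e:zero}. It also shows that the coefficient of $\lambda^{-1}$ in \eqref{e:zero} vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:weyl}]
Let $\chi$ be as in Theorem \ref{t:zero}. Choose $\chi_1$, supported where $\chi=1$, with $\check\chi_1\ge0$ and $\check\chi_1(0)>0$. Then $I_{\chi_1}=\check\chi_1*I_\chi=O(\lambda^{d-1})$, and hence $N_B(\lambda+1)-N_B(\lambda)=O(\lambda^{d-1})$. Extend $N_B$ by zero to negative $\lambda$. As $\int\check\chi=1$, it follows that
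\[
N_B(\lambda)=\check\chi*N_B(\lambda)+O(\lambda^{d-1})=\int_{-\infty}^\lambda I_\chi+O(\lambda^{d-1}).
\]
Now integrate \eqref{e:zero}. When $d=1$ no logarithm arises, because the coefficient of $\lambda^{-1}$ vanishes.
\end{proof}

\subsection{Generic Metrics}

Let $\mathcal E$ be the Fr\'echet space of real smooth invariant functions on $W$. For $f\in\mathcal E$ let $\Phi^t_f$ be the flow of $e^{-f}p$. We identify the sets $Z$ for different $f$ by radial projection.

Fix a closed subgroup $H\subset G$, and let $\mathcal Y$ be the set of orbits in $Z$ with stabilizer conjugate to $H$. Only finitely many of these sets are non-empty, and each is invariant under the flow. By the theorem of Sjamaar and Lerman \cite[Theorem 2.1]{SL}, the orbit type strata of a symplectic quotient are symplectic manifolds. In our case this says that $\mathcal Y$ is a manifold and that $T_{[z]}\mathcal Y/\R\Xi$ is the symplectic space $N_z^H$ of $H$-fixed vectors, when $G_z=H$.

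The involution $\iota(x,\xi)=(x,-\xi)$ acts on $\mathcal Y$. It reverses the flow and the sign of $\omega$. Its fixed set $\Lambda$ is therefore a submanifold of dimension $(\dim\mathcal Y-1)/2$, to which the flow is nowhere tangent.

Call an orbit segment $y:[0,\tau]\to\mathcal Y$ \emph{simple} in either of two cases:
\begin{itemize}
\item[(a)] it is a closed orbit of least period $\tau$ that does not meet $\Lambda$;
\item[(b)] its endpoints, and no other points of it, lie on $\Lambda$.
\end{itemize}
A closed orbit that meets $\Lambda$ returns to $\Lambda$ after half a period. So every closed orbit is an iterate of a segment of type (a), or of a segment of type (b) followed by its reversal.

In the next three lemmas we rename the metric under consideration so that $f=0$. Lift a simple segment to $\Phi^tz$, with $G_z=H$, and let $\gamma$ be the corresponding geodesic in $W$. For $v\in E_z^\omega$ let $J_v(t)$ be the projection of $d\Phi^tv$ to $TW$.

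\begin{lem}\label{l:arc}
There is an open interval $I\subset(0,\tau)$, on which $\gamma$ has stabilizer $H$, such that $\Sigma=G\gamma(I)$ is a submanifold disjoint from $G\gamma([0,\tau]\setminus I)$. If $v\in E_z^\omega\setminus E_z$, the component $J_v^\perp$ normal to $\Sigma$ does not vanish on any open subinterval of $I$.
\end{lem}

\begin{proof}
By the slice theorem, $\gamma(t)$ has stabilizer $H$ outside a discrete set of times. At such times its image $\bar\gamma$ is a geodesic of the stratum $W_{(H)}/G$, and the velocity of $\bar\gamma$ determines $y(t)$. Fix a small compact interval $I_0\subset(0,\tau)$ of these times.

Suppose that $\bar\gamma(t_1)=\bar\gamma(t_2)$, with $t_1\in I_0$, $t_2\in[0,\tau]$ and $t_1\ne t_2$. If the two velocities were parallel, then $y(t_2)=y(t_1)$ or $y(t_2)=\iota y(t_1)$. In the first case $y$ would have a period less than $\tau$. In the second case $y(\frac{t_1+t_2}2)$ would lie on $\Lambda$. Both contradict simplicity. So these pairs $(t_1,t_2)$ are isolated. They do not accumulate at the diagonal, and hence they are finite in number. Choose $I\subset I_0$ to avoid them.

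Suppose that $J_v$ is tangent to $\Sigma$ on an open subinterval. There we can write
\[
d\Phi^tv=X(t)_{\Phi^tz}+a(t)\,\Xi+\delta(t),
\]
with $X(t)\in\g$ and $\delta(t)$ vertical. Since $\delta(t)\in E^\omega_{\Phi^tz}$, it is a covector that annihilates $T\Sigma$. The fields $d\Phi^tv$ and $\Xi$, and the fields generated by fixed elements of $\g$, are invariant under the flow. Take the Lie derivative along $\Xi$ and project to $W$. Since $\partial_\xi^2p\cdot\delta$ is the metric dual $\delta^\sharp$, we obtain
\[
\delta^\sharp=X'(t)_{\gamma(t)}+a'(t)\gamma'(t)\in T\Sigma .
\]
Thus $\delta=0$ and $v\in E_z$.
\end{proof}

\begin{lem}\label{l:first}
The differential of $(f,t)\mapsto\Phi_f^t(y(0))\in\mathcal Y$ at $(0,\tau)$ is surjective.
\end{lem}

\begin{proof}
Varying $t$ gives $\Xi$. Let $u\in\mathcal E$ vanish along $\gamma$, and let $\delta_u$ be the derivative of $\Phi_{su}^\tau z$ at $s=0$. Variation of constants gives
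\[
\omega(\delta_u,d\Phi^\tau v)=\pm\int_0^\tau du(J_v(t))\,dt .
\]
Take a non-zero vector of $N_z^H$, represented by an $H$-fixed $v$. Then $J_v^\perp$ extends to an equivariant normal field on $\Sigma$. Let $u$ be the fibrewise linear function that this field defines on a tubular neighbourhood of $\Sigma$, multiplied by an invariant cut-off $\beta\ge0$ supported near one orbit of $\Sigma$. By Lemma \ref{l:arc} the integral equals $\int_I\beta|J_v^\perp|^2dt>0$. So no non-zero vector of $N^H_{\Phi^\tau z}$ is $\omega$-orthogonal to all the $\delta_u$, and they span this space.
\end{proof}

\begin{lem}\label{l:second}
Let $T>0$ be a period of $\gamma$. There is $u\in\mathcal E$ such that $\Phi^t_{su}z=\Phi^tz$ for all $s$ and $t$, and such that $\gamma$ is nondegenerate for the period $T$ for all but finitely many $s\in[-1,1]$.
\end{lem}

\begin{proof}
Take $u=\beta\operatorname{dist}(\cdot,\Sigma)^2$, with $\beta$ as above. This function vanishes to second order along $G\gamma(\R)$. So the orbit of $z$ and the spaces $N_z$ and $\Gamma_z$ do not depend on $s$.

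Fix $g$ with $g\Phi^Tz=z$, and let $P_s$ be the corresponding Poincar\'e map. The other Poincar\'e maps at $z$ are $hP_s$, with $h\in H$. The linearized Hamilton equations are affine in $s$. Hence $P_s$ is real analytic in $s$, and for $0\ne v\in N_z$,
\begin{equation}\label{e:monotone}
\omega(P_s^{-1}\partial_sP_sv,v)=\pm\int_0^T\Hess u(J_v,J_v)\,dt=\pm2\int_0^T\beta|J_v^\perp|^2dt\ne0 .
\end{equation}
Here $J_v$ is computed for the metric with parameter $s$, to which Lemma \ref{l:arc} also applies.

Consider the set of $(s,h,v)\in[-1,1]\times H\times(\Gamma_z/E_z)$ with $|v|=1$ and $hP_sv=v$. It is compact and semianalytic, so it is a finite union of connected analytic submanifolds \cite{BM}. Differentiating along a curve in one of them gives
\[
Yv+\dot s\,h\,\partial_sP_sv+(hP_s-1)\dot v=0,\qquad Y=\dot hh^{-1}\in\g_z .
\]
Pair this with $v$ under $\omega$. The first term gives zero because $v$ lies in the cone. The last gives zero because $hP_s$ is symplectic and fixes $v$. What remains is $\dot s$ times \eqref{e:monotone}, so $\dot s=0$. Hence only finitely many values of $s$ occur.
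\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic}]
Consider a simple segment for some $f_0\in\mathcal E$. In case (a), consider the equation $\Phi_f^t(y)=y$, with $y$ in a hypersurface through $y(0)$ transverse to the flow. In case (b), consider the equation $\Phi_f^t(y)\in\Lambda$, with $y\in\Lambda$. Locally, each is a system $F(f,y,t)=0$ with as many equations as unknowns $(y,t)$. Its solutions are closed orbits of period $t$ in case (a), and $2t$ in case (b).

By Lemma \ref{l:first} we can choose a finite-dimensional subspace $\mathcal E_0\subset\mathcal E$, an open neighbourhood $\mathcal O$ of $f_0$ and a compact neighbourhood $\mathcal K$ of $(y(0),\tau)$ with the following property: near $\mathcal O\times\mathcal K$, the differential of $F$ in the directions of $\mathcal E_0$ and $(y,t)$ is onto. The space $\mathcal E\times\mathcal Y\times\R$ is second countable. So countably many of these systems account for all simple segments, for all $f$ and all $H$.

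Fix one system and an integer $k\ge1$. Let $\mathcal B$ be the set of $f\in\mathcal O$ for which some solution in $\mathcal K$ is degenerate for $k$ times the above period. Within the single stratum $\mathcal Y$ the spaces $N_z$, the cones and the Poincar\'e maps vary continuously. Thus degeneracy is a closed condition, and $\mathcal B$ is closed in $\mathcal O$.

We claim that $\mathcal B$ has no interior. Given $f\in\mathcal O$, Sard's theorem provides an arbitrarily small perturbation in $\mathcal E_0$ after which $\partial_{(y,t)}F$ is invertible at every solution in $\mathcal K$. These solutions are then finite in number. Under further small perturbations they continue uniquely, and every solution in $\mathcal K$ is one of their continuations. Apply Lemma \ref{l:second} to the simple segment underlying each solution in turn. Take each perturbation so small that the solutions already treated remain nondegenerate. The resulting function lies outside $\mathcal B$, which proves the claim.

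The union of the countably many sets $\mathcal B$ is therefore meagre. For $f$ outside this union, every relatively closed geodesic is nondegenerate for all positive periods. It is then nondegenerate for negative periods too, as the Poincar\'e maps are simply inverted. The remaining assertions follow from Theorems \ref{t:clean} and \ref{t:zero}, since $\mathcal T$ is closed.
\end{proof}

\section{Examples}

All of our examples come from suspensions. Let $G$ be $SO(2)$ or $SO(3)$, acting isometrically on $W$. Choose a homomorphism with dense image from the fundamental group of a closed surface of genus two to $G$. Its suspension, with the local product metric, is a Riemannian foliation with zero mean curvature. The basic spectrum is the $G$-invariant spectrum of $W$, and the leaves through the fixed points of $G$ are compact.

For the first two examples let $G=SO(3)$ and $W=(\R/\ell\Z)\times S^3$, with metric
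\[
a(r)^2ds^2+dr^2+\sin^2r\;g_{S^2}.
\]
Here $a>2/3$ is smooth, even and $2\pi$-periodic, with $a(0)=1$. The circle $\gamma=\{r=0\}$ is a closed geodesic of length $\ell$, and it is a whole component of the singular set.

Along $\gamma$ we have $G_z=SO(3)$ and $N_z=\R^2\otimes\R^3$, and the cone $\Gamma_z/E_z$ consists of the decomposable tensors. The Poincar\'e maps are $P_0\otimes h$, with $h\in SO(3)$, where $P_0$ is the time $\ell$ map of the equation $J''=a''(0)J$. Thus $\gamma$ is nondegenerate for the period $\ell$ exactly when neither $1$ nor $-1$ is an eigenvalue of $P_0$.

The singularity at $\ell$ can also be computed directly. Multiplication by $\sin r$ identifies invariant functions with functions odd in $r$ on the torus with metric $a^2ds^2+dr^2$. It turns the Laplacian into the Laplacian of the torus plus the smooth potential $(a'/a)\cot r-1$.

Take $\ell$ smaller than the injectivity radius of the cylinder $\R\times(\R/2\pi\Z)$ with this metric. Let $D_\pm(r)$ be the distance on the cylinder from $(0,r)$ to $(\ell,\pm r)$. For $\chi$ supported close to $\ell$ with $\chi(\ell)=1$, the method of images and the Hadamard parametrix (compare \cite[Lemma 5.1.3]{So}) give
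\begin{equation}\label{e:example}
I_\chi(\lambda)=\lambda^{1/2}\int\bigl(e^{i\lambda D_+(r)}b_+-e^{i\lambda D_-(r)}b_-\bigr)\,dr+O(\lambda^{-\infty}).
\end{equation}
The amplitudes $b_\pm(r,\lambda)$ are classical of order zero and are supported where $D_\pm\in\operatorname{supp}\chi$. They have the same non-zero leading term at $r=0$. The two translations $s\mapsto s\pm\ell$ contribute equally. The reflection without translation is negligible, since its displacement function has no critical value near $\ell$.

\subsection{An Elliptic Geodesic in a Singular Stratum}\label{s:elliptic}

Suppose that $a''(0)=-(\theta/\ell)^2$ with $0<\theta<\pi$. Then $P_0$ has eigenvalues $e^{\pm i\theta}$, so $\gamma$ is nondegenerate. If $h$ is a rotation through the angle $\varphi$, then
\[
\det(1-P_0\otimes h)=8(1-\cos\theta)(\cos\varphi-\cos\theta)^2 .
\]
This vanishes on the hypersurface $\varphi=\theta$ of $SO(3)$. There the normal Hessian of $\psi$ degenerates, and the Duistermaat--Guillemin density $|\det(1-P_0\otimes h)|^{-1/2}$ is not integrable. Ellipticity persists under small invariant perturbations of the metric. So Theorem \ref{t:generic} would be false if nondegeneracy excluded the eigenvalue $1$.

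The order given by Theorem \ref{t:clean} is attained here. The second variation formula gives
\[
D_\pm(r)=\ell+\frac{\theta(\cos\theta\mp1)}{\ell\sin\theta}\,r^2+O(r^3).
\]
The two Hessians have opposite signs. So the leading contributions of $r=0$ to the two terms of \eqref{e:example} differ in phase by $\pi/2$, and their sum has exact order $\lambda^0$.

\subsection{Cleanness Within a Stratum Is Not Sufficient}\label{s:degenerate}

Now take $a=1+(1-\cos r)^2$. A relatively closed geodesic that winds in the $s$ direction has length at least $\ell$, with equality only for $\gamma$ and its reversal. One that does not wind is a meridian, of period at least $2\pi$. So the fixed set at time $\ell$ consists of two whole components of a stratum of $Z$, on which $\Phi^\ell$ is the identity. Within that stratum it is clean.

We have $D_\pm(r)\ge\ell$, with equality only at $r=0$. Since $D_-(r)\ge\sqrt{\ell^2+4r^2}$ near $r=0$, the second term of \eqref{e:example} is $O(1)$.

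For the first term, $D_+(r)\le\ell a(r)=\ell(1+r^4/4+O(r^6))$. If the second coordinate of the minimizing geodesic moves a distance $\delta$ away from $r$, then $\ell^2+4\delta^2\le D_+^2$. So $\delta=O(r^2)$, and therefore $D_+(r)=\ell+\ell r^4/4+O(r^5)$. It follows that
\[
I_\chi(\lambda)=c\,e^{i\lambda\ell}\lambda^{1/4}+O(1),\qquad c\ne0 .
\]
The leading singularity is a multiple of $(t-\ell-i0)^{-5/4}$. No expansion with exponents in $\frac12\Z$, such as those of \cite{S1,S2}, holds at this period.

\subsection{Round Spheres}\label{s:spheres}

Let $SO(2)$ act on $S^{d+1}$ by rotating a coordinate plane. The orbit space has dimension $d$, and the invariant eigenvalues are among the numbers $k(k+d)$. Thus $N_B$ grows like $\lambda^d$ but has only $O(\lambda)$ jumps below $\lambda$. Infinitely many of the jumps have size at least a fixed multiple of $\lambda^{d-1}$, so Corollary \ref{c:weyl} is sharp.

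Conjecture 2.5 of \cite{Ri} has a second part, which predicts that $h_j=0$ for odd $j$ when the action preserves an orientation. This part is false. For $SO(3)$ acting on $S^3$ with two fixed points, the invariant eigenvalues are $k(k+2)$, $k\ge0$, each of multiplicity one. Hence
\[
\Tr e^{-\tau\Delta_B}=\tfrac12e^\tau\bigl(\sqrt{\pi/\tau}-1\bigr)+O(\tau^\infty),
\]
and $h_1\ne0$. So the half-integer steps in \eqref{e:heat} are needed even in the oriented case.

\end{document}
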